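\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Expl}[Thm]{Example}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Folds and Finite Blocking]{Folds of the Exponential Map and the Finite Blocking Conjecture for Surfaces and for Manifolds without Conjugate Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Riemannian manifold with finite blocking: the geodesics joining any two given points can be intercepted by finitely many other points. It is conjectured that a closed manifold with this property is flat. We prove this conjecture in dimension two, where the sphere and the projective plane had remained open. We also prove it in every dimension for manifolds without conjugate points, with no uniform bound on the number of blocking points, and for metrics close to a flat torus. We view the geodesics between two points as the folds of a Lagrangian map and follow them away from its caustic. The main step is a local theorem: if enough folds keep enough common points when the endpoints move, then the curvature vanishes. A few examples explain the role of our assumptions.
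\end{abstract}

\maketitle

\section{Motivation}\label{S-Motiv}

Consider a light source at a point $x$ of a complete Riemannian manifold $M$, and an observer at a point $y$, possibly equal to $x$. A \emph{blocking set} for $(x,y)$ is a subset of $M\setminus\{x,y\}$ which meets every nonconstant geodesic segment from $x$ to $y$. The manifold has \emph{finite blocking}, or is \emph{secure}, if each pair has a finite blocking set. The blocking is \emph{uniform} if these sets can be chosen of bounded cardinality. It is enough to block the segments whose interior avoids $x$ and $y$, since each segment from $x$ to $y$ contains one of these.

On the flat torus $\bR^N/\bZ^N$, the segments from $x$ to $y$ have at most $2^N$ different midpoints, so that the torus has uniform finite blocking. So does every closed flat manifold \cite{GS}. The converse is the following conjecture; see Lafont--Schmidt \cite{LS} and Burns--Gutkin \cite{BuG}.

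\smallskip
\noindent
\textbf{Conjecture.} A closed Riemannian manifold with finite blocking is flat.

\smallskip
The cases of which we are aware are collected in the next statement.

\begin{Thm}\label{T-Known}
A closed manifold $M$ with finite blocking is flat if

\noindent
a) $M$ is locally symmetric \cite{GS}, or

\noindent
b) $M$ has nonpositive curvature \cite{LS,BuG}, or

\noindent
c) $M$ has no conjugate points and the blocking is uniform \cite{BuG}, or

\noindent
d) $M$ is a surface other than the sphere and the projective plane \cite{BaG}.
\end{Thm}

Besides, a generic metric does not have finite blocking \cite{GK}, and there are analytic metrics on $\bS^2$ for which no pair has a finite blocking set \cite{GL}.

The proofs of (b)--(d) rely on an infinite fundamental group, through volume growth or through minimizing geodesics in the universal cover. Neither tool is available on the sphere. To our knowledge, the following case of the conjecture has been open since the work of Bangert and Gutkin \cite{BaG}.

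\smallskip
\noindent
\textbf{Problem A.} To show that no metric on the two-sphere or on the projective plane has finite blocking.

\smallskip
In (c), uniformity yields polynomial growth of the fundamental group, from which flatness follows. Without uniformity, the argument of \cite{BuG} only shows that the topological entropy vanishes.

\smallskip
\noindent
\textbf{Problem B.} To remove the uniformity assumption from Theorem \ref{T-Known} (c).

\smallskip
Our language of folds and caustics follows the work of Bardos, Golse, Markowich and Paul \cite{BGMP} on monokinetic measures. They study the projection on configuration space of a manifold transported by a Hamiltonian flow, without classifying the singularities of this projection. They define the caustic as the image of the critical set together with a further negligible set of unwanted initial data. By the area formula, this enlarged caustic is still negligible. Off the caustic they count the folds, and in the $C^1$ case they follow each fold as a regular branch (Theorems 2.3 and 2.5 in \cite{BGMP}). For smooth maps the underlying facts are classical, and the area formula was already used to count geodesics by Berger and Bott \cite{BB}.

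We use a similar scheme for the fibers $T_xM$ transported by the geodesic flow. The folds above $y$ are then the geodesics from $x$ to $y$. Finite blocking forces infinitely many folds through a common point, and for a generic pair $(x,y)$ this coincidence survives when $x$ and $y$ move. The conjecture thus leads to a question in local differential geometry.

\smallskip
\noindent
\textbf{Problem C.} To find the metrics for which many geodesics from $x$ to $y$ keep common intermediate points as $(x,y)$ ranges over an open set.

\smallskip
Section \ref{S-Main} states our answers to Problems A--C, and section \ref{S-Expl} lists examples which delimit them. Section \ref{S-Folds} deals with the folds and the caustic. The theorems are proved in sections \ref{S-Local}--\ref{S-NoConj}, and the examples are checked in section \ref{S-ProofEx}.

\section{Main results I: Answering Problems A--C}\label{S-Main}

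\subsection{Assumptions and notation}

Everywhere below, $(M,g)$ is a complete, connected $C^\infty$ Riemannian manifold without boundary, of dimension $N\ge2$, with curvature tensor $R$. We denote by $\Pi:TM\to M$ the projection and by $\Phi_t$ the geodesic flow on the unit tangent bundle $SM$. Set
$$
F:\,TM\setminus0\ni v\mapsto(\Pi v,\exp v)\in M\times M\,.
$$
We identify $v\in F^{-1}(x,y)$ with the segment $[0,1]\ni t\mapsto\exp(tv)$ from $x$ to $y$. The number of folds of length at most $T$ is
$$
\cN_T(x,y):=\#\{v\in F^{-1}(x,y)\,|\,|v|\le T\}\,.
$$
Let $Z$ be the critical set of $F$, that is, the set of segments with conjugate endpoints. Let $E$ be the set of $v\neq0$ such that the complete geodesic $\bR\ni t\mapsto\exp(tv)$ passes through $\Pi v$ for some $t\ne0$, or through $\exp v$ for some $t\ne1$. In the manner of \cite{BGMP}, we call \emph{caustic} the set
\be\label{DefC}
C:=F(Z\cup E)\,.
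\ee

\begin{Def}
A family of vectors in an $N$-dimensional real vector space is $\de$-spread if no nonzero homogeneous polynomial of degree $\de$ vanishes on all of them. It is spread if it is $\de$-spread for all $\de\ge1$.
\end{Def}

We shall use the following elementary facts freely. A $\de$-spread family is $\de'$-spread for $\de'\le\de$, and it has a finite $\de$-spread subfamily. For finite families, being $\de$-spread is an open condition. If a $2\de$-spread family is split in two parts, one part is $\de$-spread; if a spread family is split in finitely many parts, one part is spread. (For the last two facts, multiply the polynomials.)

\subsection{Answering Problem C: folds with common points}

\begin{Def}
A branch over an open set $O\subset M\times M$ is a smooth map $v:O\to TM\setminus0$ such that $F\circ v=\Id$. A node of a finite family $(v_i)_{i\in I}$ of branches is a map $z:O\to M$ for which there are smooth functions $t_i:O\to\bR$ with
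$$
z(r)=\exp(t_i(r)v_i(r))\quad\hbox{ for all }r\in O\hbox{ and }i\in I\,.
$$
Two nodes $z,z'$ are independent if $(z,z'):O\to M\times M$ is a local diffeomorphism.
\end{Def}

The two projections of $O$ on $M$, which we denote by $x$ and $y$, are always nodes. Set
\be\label{DefmD}
m:=N^3+3\,,\qquad D:=3\cdot2^m\,.
\ee
These constants are not meant to be optimal. The following theorem makes no blocking assumption.

\begin{Thm}\label{T-Local}
Let $(v_i)_{i\in I}$ be a finite family of branches over $O$ such that $(v_i(r))_{i\in I}$ is $2D$-spread for each $r\in O$. Assume that it has nodes $z_1,\ldots,z_m$ such that $x,y,z_1,\ldots,z_m$ are pairwise independent. Then $R=0$ on $x(O)$.
\end{Thm}

It has the following global consequence, in any dimension.

\begin{Thm}\label{T-Cone}
Assume that $M$ has finite blocking. There is a residual set $G\subset M\times M$ with the following property: if $(x,y)\in G$ and $F^{-1}(x,y)$ is spread in $T_xM$, then $R$ vanishes at $x$.
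\end{Thm}

\subsection{Answering Problem A: surfaces}

In the plane, any infinite set of directions is spread. This leads to our main result.

\begin{Thm}\label{T-Surf}
A complete connected surface which is not diffeomorphic to $\bR^2$ has finite blocking if and only if it is flat. In particular, no smooth metric on the sphere or on the projective plane has finite blocking, and the conjecture is true for $N=2$.
\end{Thm}

The proof does not use Theorem \ref{T-Known} (d).

\begin{Cor}\label{C-Surf}
a) In a manifold with finite blocking, each closed embedded totally geodesic surface is flat.

\noindent
b) Let $N\ge3$. No metric on $\bS^N\subset\bR^3\times\bR^{N-2}$ which is invariant under $(x',x'')\mapsto(x',-x'')$ has finite blocking.
\end{Cor}

\subsection{Answering Problem B: geodesics without conjugate points}

Consider the following condition.

\smallskip
\noindent
(H) For all nonempty open sets $U,V\subset M$, the unit vectors based in $U$ whose complete geodesic has no conjugate points and enters $V$ at some positive time form a set of positive Liouville measure.

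\begin{Thm}\label{T-NoConj}
a) A closed manifold with finite blocking which satisfies (H) is flat.

\noindent
b) A closed manifold with finite blocking and without conjugate points is flat.

\noindent
c) Each flat metric on the $N$-torus has a $C^\infty$ neighborhood in which the only metrics with finite blocking are the flat ones.
\end{Thm}

We do not prove the conjecture for general metrics in dimension $N\ge3$. There, Theorem \ref{T-Cone} only says that in a counterexample, the geodesics from a generic point where $R\ne0$ to a generic point of $M$ would all start in a proper algebraic cone.

\section{Main results II: Examples and counterexamples}\label{S-Expl}

\subsection{On the assumptions in Theorem \ref{T-Surf}}

Although our argument takes place near a generic pair, blocking is needed at exceptional pairs as well.

\begin{Expl}\label{E-Sphere}
On the round sphere, each pair which is not antipodal has a blocking set with at most two points. Antipodal pairs have no finite blocking set.
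\end{Expl}

Nor can the topological restriction be dropped.

\begin{Expl}\label{E-Hyp}
The hyperbolic plane has uniform finite blocking.
\end{Expl}

\subsection{On the assumptions in Theorem \ref{T-Local}}

For $N\ge3$, the spreading condition cannot be replaced with a lower bound on the number of directions.

\begin{Expl}\label{E-Prod}
a) On a flat torus, there are families of branches which satisfy all the assumptions of Theorem \ref{T-Local}.

\noindent
b) On the product of the round sphere $\bS^2$ with a circle, there are families with arbitrarily many pairwise non-proportional branches and arbitrarily many pairwise independent nodes, including $x$ and $y$.
\end{Expl}

\section{The folds and the caustic}\label{S-Folds}

In this section $M$ has finite blocking. Our first lemma uses the halving argument of \cite{BuG,LS}.

\begin{Lem}\label{L-Finite}
One has $\cN_T(x,y)<\infty$ for all $x,y\in M$ and $T>0$.
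\end{Lem}

\begin{proof}
Assume that $\cN_T(x,y)=\infty$. Infinitely many of the corresponding segments pass through the same point $z$ of a finite blocking set. This point cuts each of them in two nonconstant pieces, one of which has length at most $T/2$. A geodesic visits a given point finitely many times in a bounded time interval, so that a given piece comes from finitely many of our segments only. Hence $\cN_{T/2}(x,z)=\infty$ or $\cN_{T/2}(z,y)=\infty$.

By induction, $\cN_{T/2^k}(x_k,y_k)=\infty$ for some points $x_k,y_k$ in the compact ball of radius $T$ centered at $x$. This is impossible once $T/2^k$ is less than the minimum of the injectivity radius on that ball.
\end{proof}

\begin{Lem}\label{L-Caustic}
The caustic $C$ is negligible and meager. If $(x,y)\notin C$, two distinct segments from $x$ to $y$ have linearly independent velocities wherever they meet.
\end{Lem}

\begin{proof}
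Let $\Lambda$ be the set of $u\in SM$ such that $\exp(tu)=\Pi u$ for some $t\ne0$. This set is $\sigma$-compact. By Lemma \ref{L-Finite} with $y=x$, it meets each fiber of $SM$ in a countable set, and so it is negligible. Now $v\in E$ if and only if $v/|v|$ or $\Phi_{|v|}(v/|v|)$ belongs to $\Lambda$. Thus $E$ is $\sigma$-compact, and negligible by Fubini's theorem. Denoting by $J_F$ the absolute value of the Jacobian of $F$, the area formula gives
$$
\int_{M\times M}\#\left(F^{-1}(r)\cap(Z\cup E)\right)dr=\int_{Z\cup E}J_F(v)\,dv=0\,.
$$
Hence $C$ is negligible. Being also $\sigma$-compact, it is meager.

Two segments which are tangent somewhere lie on the same complete geodesic. If they join $x$ to $y$ and $(x,y)\notin C$, this geodesic passes exactly once through $x$ and exactly once through $y$. The two segments then coincide.
\end{proof}

If $r_0\notin C$, each element of $F^{-1}(r_0)$ extends to a unique branch near $r_0$, by the inverse function theorem.

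\begin{Lem}\label{L-Persist}
There is a residual set $G\subset(M\times M)\setminus C$ with the following property. Let $r_0\in G$, and let $v_1,\ldots,v_n\in F^{-1}(r_0)$, with $n\ge2$, be distinct segments passing through a common point $z_*$. Then, near $r_0$, the corresponding branches have a node $z$ with $z(r_0)=z_*$.
\end{Lem}

\begin{proof}
The regular set of $F$ is covered by the images of countably many branches. Choose finitely many of these branches $v_1,\ldots,v_n$, and compact intervals $I_1,\ldots,I_n$ with rational endpoints. Write $\gamma^r_i(t):=\exp(tv_i(r))$. The set
$$
K:=\{r\,|\,\gamma^r_1(I_1)\cap\ldots\cap\gamma^r_n(I_n)\ne\varnothing\}
$$
is closed in the common domain of these branches, so that $K\setminus\operatorname{int}K$ is nowhere dense. There are countably many such sets $K$. Let $G$ be the complement of the union of $C$ and of all the sets $K\setminus\operatorname{int}K$.

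Let now $r_0\in G$ and $\gamma_i^{r_0}(t_i^*)=z_*$ for $i=1,\ldots,n$. We work in a chart near $z_*$. By Lemma \ref{L-Caustic}, for each $i\ge2$ there is a linear map $\ell_i:\bR^N\to\bR^2$ sending $\dot\gamma_1^{r_0}(t_1^*)$ and $\dot\gamma_i^{r_0}(t^*_i)$ to a basis. By the implicit function theorem, for $r$ near $r_0$ the equation
\be\label{Cross}
\ell_i\left(\gamma^r_1(t_1)-\gamma^r_i(t_i)\right)=0
\ee
has exactly one solution $(t_1,t_i)$ in a fixed neighborhood $W_i$ of $(t_1^*,t_i^*)$, and this solution is smooth in $r$. Choose intervals $I_i$ as above, containing $t_i^*$ in their interior, with $I_1\times I_i\subset W_i$ for all $i\ge2$. Then $r_0\in K$, and therefore $r_0\in\operatorname{int}K$. For $r$ near $r_0$, there are thus times $t_i(r)\in I_i$ such that $\gamma^r_i(t_i(r))$ does not depend on $i$. These times solve (\ref{Cross}), so that they are smooth in $r$ and equal to $t_i^*$ at $r_0$.
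\end{proof}

\begin{Lem}\label{L-Indep}
Consider a family of branches over $O$, two of which have linearly independent velocities at both endpoints, everywhere on $O$. Let $z,z'$ be nodes with $z\ne z'$ everywhere. Then $z$ and $z'$ are independent on a dense open subset of $O$.
\end{Lem}

\begin{proof}
Otherwise $(z,z')$ has constant rank less than $2N$ on some nonempty open set. Then $z$ and $z'$ are constant along some curve $s\mapsto r(s)=(x(s),y(s))$ with $\dot r\ne0$. The portion of the geodesic $v_i(r(s))$ between these two nodes is an element of $F^{-1}(z,z')$ depending continuously on $s$. By Lemma \ref{L-Finite} it is constant. Hence $x(s)$ and $y(s)$ slide along a fixed complete geodesic, so that $\dot x$ and $\dot y$ are tangent to the $i$-th segment, for each $i$. This forces $\dot x=0$ and $\dot y=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T-Local}}\label{S-Local}

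It suffices to find one point of $x(O)$ where $R=0$. Indeed, the same conclusion then holds for each nonempty open subset of $O$, and $R$ is continuous. We may therefore shrink $O$, that is, replace it with a nonempty open subset, whenever needed.

\subsection{The symplectic forms of the branches}

For a node $z$, let $u^z_i:O\to SM$ be the unit velocity of the $i$-th geodesic at time $t_i$. Thus $u_i^z=\Phi_{s}(u_i^x)$ with $s=t_i|v_i|$. The geodesic flow preserves the Liouville $1$-form, which equals $1$ on its generator. Hence $\la u_i^z,dz\ra=\la u_i^x,dx\ra+ds$, and the $2$-form
\be\label{DefOm}
\om_i:=d\la u_i^z,dz\ra
\ee
on $O$ does not depend on the node $z$. In particular it vanishes on the fibers of each node.

Since $v_i$ is a local diffeomorphism, $u_i^x$ is a submersion. Therefore $\ker\om_i$ is the two-dimensional space of vectors sent by $du_i^x$ to multiples of the generator of $\Phi_t$. For each node $z$, it follows that $dz(\ker\om_i)\subset\bR u_i^z$. Taking $z=x$ and $z=y$, we find
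$$
\ker\om_i=\bR u_i^x\times\bR u_i^y\,.
$$

Write $dz_k=A_kdx+B_kdy$. The maps $A_k$ and $B_k$ are invertible by independence, and both $A_ku_i^x$ and $B_ku_i^y$ are multiples of $u_i^{z_k}$. Thus each $u_i^x$ is an eigenvector of $A_k^{-1}B_kB_1^{-1}A_1$. Being an eigenvector of a given endomorphism is expressed by quadratic equations, and the family $(u_i^x)$ is $2$-spread. This endomorphism is therefore a scalar $\tau_k$.

Shrink $O$ and identify $T_xM$ with $\bR^N$ by a smooth frame. Set
$$
\xi:=dx\,,\qquad\eta:=A_1^{-1}B_1dy\,,\qquad a_i:=u_i^x\,.
$$
Then $(\xi,\eta)$ is a coframe on $O$, and $dz_k=A_k(\xi+\tau_k\eta)$, with $\tau_1=1$. Since $\om_i$ vanishes on $\{\xi=0\}$ and on $\{\eta=0\}$, there is a matrix $S_i$ such that
\be\label{OmS}
\om_i(W,W')=\eta(W)\cdot S_i\xi(W')-\eta(W')\cdot S_i\xi(W)\,,
\ee
where the dot is the standard inner product of $\bR^N$. Since $\om_i$ also vanishes on $\{\xi+\eta=0\}$, and in view of its kernel,
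\be\label{SymS}
S_i^T=S_i\,,\qquad\ker S_i=\bR a_i\,.
\ee

We call \emph{admissible} any coframe of the form $(P(\alpha\xi+\beta\eta),P(\alpha'\xi+\beta'\eta))$, where $P$ is a smooth invertible matrix and $\alpha,\beta,\alpha',\beta'$ are smooth functions with $\alpha\beta'\ne\alpha'\beta$. Because $S_i$ is symmetric, (\ref{OmS}) and (\ref{SymS}) hold in each admissible coframe, with a new matrix $S_i$ and with $a_i$ replaced by any nonzero multiple of $Pa_i$. Given an admissible coframe $(\xi,\eta)$ and $h\in\bR^N$, we denote by $X_h$ and $Y_h$ the vector fields on which $(\xi,\eta)$ takes the values $(h,0)$ and $(0,h)$ respectively.

The next definition retains the properties of nodes that we need.

\begin{Def}
A station, on an open subset of $O$, consists of a map $z$ into $M$, of isomorphisms $L(r):\bR^N\to T_{z(r)}M$, of functions $(\alpha,\beta)\ne(0,0)$, and of unit vector fields $u_i$ along $z$, all of them smooth, such that
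$$
dz=L(\alpha\xi+\beta\eta)\,,\qquad u_i\in\bR La_i\,,\qquad d\la u_i,dz\ra=\om_i\quad\hbox{ for all }i\in I\,.
$$
Its Gram matrix $Q$ is defined by $h\cdot Qh'=\la Lh,Lh'\ra$. Two stations are conformal where their Gram matrices are proportional, and independent where their pairs $(\alpha,\beta)$ are not proportional.
\end{Def}

These notions do not depend on the admissible coframe. The nodes $x,z_1,\ldots,z_m$ are stations. For any station, the absence of torsion gives
\be\label{OmNabla}
\om_i(W,W')=\la\nabla_Wu_i,dz(W')\ra-\la\nabla_{W'}u_i,dz(W)\ra\,.
\ee

\subsection{There are few conformal classes of stations}

\begin{Lem}\label{L-Conf}
Assume that $(a_i(r))_{i\in I}$ is $D$-spread. Among any $m$ stations defined near $r$ with $\alpha(r)\ne0$, two are conformal at $r$.
\end{Lem}

\begin{proof}
Consider first one such station. Rescaling $L$, we may write $dz=L(\xi+\tau\eta)$. The field $T_h:=Y_h-\tau X_h$ lies in $\ker dz$. Evaluating (\ref{OmS}) and (\ref{OmNabla}) on $(T_h,X_{h'})$ gives $h\cdot S_ih'=\la\nabla_{T_h}u_i,Lh'\ra$, that is,
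$$
L^{-1}\nabla_{T_h}u_i=Q^{-1}S_ih\,.
$$
Write $La_i=f_iu_i$, so that $f_i^2=a_i\cdot Qa_i$, and set $\Gamma(h):=L^{-1}\nabla_{T_h}L$. Differentiating $La_i=f_iu_i$ along $T_h$, we obtain
\be\label{Key}
f_iQ^{-1}S_ih\equiv da_i(Y_h)-\tau\,da_i(X_h)+\Gamma(h)a_i\quad\hbox{ modulo }\bR a_i\,.
\ee
The right hand side depends on the station only through $(1,\tau,\Gamma)\in\bR^{2+N^3}$, and it does so linearly.

Take now $m=N^3+3$ stations, labeled by $k$, and evaluate everything at $r$. There are real numbers $\mu_k$, not all zero, such that $\sum_k\mu_k(1,\tau_k,\Gamma_k)=0$. By (\ref{Key}),
$$
\sum_k\mu_kf_{ik}Q_k^{-1}S_ih\in\bR a_i\quad\hbox{ for all }h\in\bR^N\hbox{ and }i\in I\,.
$$
For $a=(a^1,\ldots,a^N)$, set $a^\perp:=(-a^2,a^1,0,\ldots,0)$. By (\ref{SymS}) we can choose $h$ with $S_ih=a_i^\perp$. Taking the inner product with $a_i^\perp$, we arrive at
\be\label{Roots}
\sum_k\pm\mu_k\rho_k(a_i)\sqrt{q_k(a_i)}=0\,,\qquad q_k(a):=a\cdot Q_ka\,,\quad\rho_k(a):=a^\perp\cdot Q_k^{-1}a^\perp\,,
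\ee
with signs which may depend on $i$ and $k$. The product
$$
\prod_{\epsilon\in\{\pm1\}^m}\ \sum_k\epsilon_k\mu_k\rho_k(a)\sqrt{q_k(a)}
$$
is even in each square root. It is therefore a polynomial in $a$, homogeneous of degree $3\cdot2^m=D$. By (\ref{Roots}) it vanishes at each $a_i$, so that it is zero. Hence one of its factors is zero in the field $\bR(a)(\sqrt{q_1},\ldots,\sqrt{q_m})$. Since $\rho_k\ne0$, the $\sqrt{q_k}$ are linearly dependent over the field $\bR(a)$ of rational functions.

A positive definite quadratic form in $N\ge2$ variables is irreducible over $\bR$. If the $q_k$ were pairwise non-proportional, no nonempty product of distinct $q_k$'s would be a square in $\bR(a)$, by unique factorization. The extension above would then have degree $2^m$, and the $\sqrt{q_k}$ would be linearly independent. Hence two of the $q_k$ are proportional.
\end{proof}

\subsection{Two conformal stations are flat}

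\begin{Lem}\label{L-Flat}
Let $\de\ge1$. Assume that, on a nonempty open set, $(a_i)_{i\in I}$ is $2\de$-spread and two stations $z,z'$ are conformal and independent. Then, on a smaller nonempty open set $O'$,

\noindent
a) one has $R=0$ on $z(O')\cup z'(O')$;

\noindent
b) there are coordinates $(p,p'):O'\to\bR^N\times\bR^N$ such that $(dp,dp')$ is admissible, and a subset $I'\subset I$, with the following property. In this coframe, with a suitable normalization of the $a_i$, the family $(a_i)_{i\in I'}$ is $\de$-spread and
$$
\la u_i,dz\ra=a_i\cdot dp\,,\qquad\la u'_i,dz'\ra=a_i\cdot dp'\quad\hbox{ for all }i\in I'\,.
$$
\end{Lem}

\begin{proof}
The maps $e:=LQ^{-1/2}$ and $e':=L'Q'^{-1/2}$ are orthonormal frames along $z$ and $z'$. Since $Q'$ is proportional to $Q$, the coframe $(e^{-1}dz,e'^{-1}dz')$ is admissible. We take it as our new $(\xi,\eta)$, and we normalize $a_i$ by $u_i=ea_i$. Then $u_i'=\pm e'a_i$, with a locally constant sign. Split $I$ according to this sign. After shrinking the open set, and replacing $e'$ with $-e'$ if necessary, we obtain a $\de$-spread subfamily $I'$ on which $u'_i=e'a_i$.

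Let $\theta,\theta'$ be the skew-symmetric matrices of $1$-forms defined by $\nabla e=e\theta$ and $\nabla e'=e'\theta'$. For $i\in I'$, set $\sigma_i:=da_i+\theta a_i$ and $\sigma'_i:=da_i+\theta'a_i$. By (\ref{OmNabla}),
\begin{align*}
\om_i(W,W')&=\sigma_i(W)\cdot\xi(W')-\sigma_i(W')\cdot\xi(W)
\\
&=\sigma'_i(W)\cdot\eta(W')-\sigma'_i(W')\cdot\eta(W)\,.
\end{align*}
Compare this with (\ref{OmS}). The pairs $(X_h,X_{h'})$ and $(Y_h,Y_{h'})$ show that $\sigma_i(X_h)\cdot h'$ and $\sigma'_i(Y_h)\cdot h'$ are symmetric in $(h,h')$. The mixed pairs give
$$
\sigma_i(Y_h)\cdot h'=h\cdot S_ih'=-\sigma'_i(X_{h'})\cdot h\,,
$$
and these expressions are symmetric as well, by (\ref{SymS}). Hence the two trilinear forms
$$
\kappa(h,a,h')=\big((\theta'-\theta)(X_h)a\big)\cdot h'\quad\hbox{ and }\quad\kappa(h,a,h')=\big((\theta'-\theta)(Y_h)a\big)\cdot h'
$$
are symmetric in $(h,h')$ when $a=a_i$ with $i\in I'$. These vectors span $\bR^N$, so that this holds for all $a$. Both forms are also skew-symmetric in $(a,h')$. As in the proof of uniqueness of the Levi-Civita connection, they must vanish:
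\begin{align*}
\kappa(h,a,h')&=-\kappa(h,h',a)=-\kappa(a,h',h)=\kappa(a,h,h')
\\
&=\kappa(h',h,a)=-\kappa(h',a,h)=-\kappa(h,a,h')\,.
\end{align*}
Thus $\theta=\theta'$, and
$$
e^{-1}R(dz(W),dz(W'))e=(d\theta+\theta\wedge\theta)(W,W')=e'^{-1}R(dz'(W),dz'(W'))e'\,.
$$
This expression vanishes for $W\in\ker dz$ and for $W\in\ker dz'$. These two spaces are complementary, so that it vanishes identically. Since $z$ and $z'$ are submersions, (a) follows.

The connection $\theta$ is flat. On a small ball we can therefore multiply $e$ and $e'$ on the right by the same orthogonal matrix function, so as to make both frames parallel. The new forms $\xi$ and $\eta$ are closed, hence equal to $dp$ and $dp'$ for some coordinates $(p,p')$. This proves (b).
\end{proof}

\subsection{Conclusion}

By Lemma \ref{L-Conf}, $O$ is the union of the finitely many closed sets on which two of the stations $z_1,\ldots,z_m$ are conformal. One of these sets has nonempty interior, and there Lemma \ref{L-Flat} applies with $\de=D$. This shows that the curvature vanishes near two of the nodes $z_k$. It remains to carry this information over to $x$.

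Replace $I$ with the $D$-spread subfamily $I'$, and set $w:=p'-p$. Shrink $O$ to a product of two balls in the coordinates $(p,w)$, and use the admissible coframe $(dp,dw)$. By Lemma \ref{L-Flat} (b), one has $d(a_i\cdot dw)=\om_i-\om_i=0$, so that $a_i$ depends on $w$ only. Hence $a_i$ and $\om_i=d(a_i\cdot dp)$ are invariant under the translations $(p,w)\mapsto(p+\zeta,w)$. \emph{These translations therefore map stations to stations.}

Write $dx=L(\alpha\,dp+\beta\,dw)$. If $\alpha$ vanished identically, then $x$, $\beta L$ and $u^x_i$ would depend on $w$ only. The kernel of $\om_i$ would contain the $N$-dimensional space $\{dw=0\}$, whereas by (\ref{OmS}) and (\ref{SymS}) it meets this space in a line. After shrinking $O$ to a smaller product of balls and rescaling $L$, we may thus assume that
$$
dx=L(dp+\tau\,dw)\,.
$$
Let $Q$ be the Gram matrix of this station. By Lemma \ref{L-Conf} applied to its translates, $Q(p,w)$ takes finitely many values up to proportionality when $p$ varies and $w$ is fixed. By continuity, its proportionality class does not depend on $p$. We distinguish two cases.

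\smallskip
\noindent
\emph{Case 1: $\tau$ depends on $p$.} Then $\tau(p+\zeta,w)\ne\tau(p,w)$ for some $\zeta$ and all $(p,w)$ in some nonempty open set. There, the station $x$ and its translate by $\zeta$ are conformal and independent. By Lemma \ref{L-Flat} (a), $R$ vanishes at some point of $x(O)$.

\smallskip
\noindent
\emph{Case 2: $\tau=\tau(w)$.} The forms $dp^l+\tau\,dw^l$ vanish on the fibers of $x$, and so do their differentials $d\tau\wedge dw^l$. On these fibers, $w$ is a system of local coordinates. Hence $d\tau\wedge dw^l=0$ for $l=1,\ldots,N$, and $\tau$ is constant because $N\ge2$.

Locally, we then have $x=\chi(p+\tau w)$ for a local diffeomorphism $\chi$, and $Q$ is the matrix of $\chi^*g$ at the point $p+\tau w$. Its class being independent of $p$, we get $\chi^*g=e^{2\phi}g_0$, where $g_0$ has constant coefficients.

The line $s\mapsto(p+sa_i(w),w)$ is tangent to $\ker\om_i$, so that $x$ maps it into a geodesic. Thus the straight line through $p+\tau w$ with direction $a_i=a_i(w)$ is, up to parametrization, a geodesic of $e^{2\phi}g_0$. Along this line,
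$$
\nabla_{a_i}a_i=2d\phi(a_i)a_i-g_0(a_i,a_i)\operatorname{grad}_{g_0}\phi\,.
$$
Hence $\operatorname{grad}_{g_0}\phi$ is a multiple of each $a_i$, and is therefore zero. (This is Weyl's classical observation that conformal metrics with the same geodesics are homothetic.) So $\chi^*g$ is flat.

\smallskip
In both cases $R$ vanishes at some point of $x(O)$, which proves Theorem \ref{T-Local}.

\section{Proofs of Theorems \ref{T-Cone} and \ref{T-Surf} and of Corollary \ref{C-Surf}}\label{S-Cone}

\subsection{Proof of Theorem \ref{T-Cone}}

Let $G$ be given by Lemma \ref{L-Persist}, and let $r_0=(x_0,y_0)\in G$ be such that $\Sigma_0:=F^{-1}(r_0)$ is spread. Notice that $x_0\ne y_0$, since $r_0\notin C$. We construct spread sets $\Sigma_0\supset\Sigma_1\supset\ldots\supset\Sigma_m$ and points $z^*_1,\ldots,z^*_m$, distinct from each other and from $x_0,y_0$, such that each segment in $\Sigma_k$ passes through $z_1^*,\ldots,z_k^*$.

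Assume that this has been done up to the index $k$. Stop each segment of $\Sigma_k$ at its first visit to the set $\{y_0,z_1^*,\ldots,z_k^*\}$. For a spread subfamily, the stopping point is one and the same point $z$. The stopped segments of this subfamily all meet a finite blocking set of $(x_0,z)$. For a further spread subfamily $\Sigma_{k+1}$, they pass through the same point $z^*_{k+1}$ of that set. This point differs from $x_0$ and $z$. It is thus reached before the stopping time, and so it is none of $y_0,z_1^*,\ldots,z_k^*$. This completes the induction.

Choose a finite $2D$-spread subfamily of $\Sigma_m$. By Lemma \ref{L-Persist}, the corresponding branches have nodes $z_1,\ldots,z_m$ with $z_k(r_0)=z_k^*$ on a neighborhood $O$ of $r_0$. If $O$ is small enough, then at each point of $O$ the branches are $2D$-spread and the nodes $x,y,z_1,\ldots,z_m$ take distinct values. By Lemma \ref{L-Caustic}, we may also assume that any two branches have independent velocities at both endpoints.

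By Lemma \ref{L-Indep}, these nodes are pairwise independent on a dense open set $O'\subset O$. Theorem \ref{T-Local} gives $R=0$ on $x(O')$, and hence at $x_0$ by continuity.

\subsection{Proof of Theorem \ref{T-Surf}}

Any two distinct points of $M$ are joined by infinitely many geodesic segments. If the fundamental group is infinite, this follows by minimizing the length in each homotopy class. Otherwise $M$ is the sphere or the projective plane, and this is a case of the theorem of Morse and Serre \cite{Serre}, which asserts it for all closed manifolds.

Assume that $M$ has finite blocking, and let $(x,y)\in G$ with $x\ne y$. By Lemma \ref{L-Caustic}, the vectors of the infinite set $F^{-1}(x,y)$ are pairwise non-proportional. A nonzero homogeneous polynomial in two variables vanishes on finitely many lines, so that $F^{-1}(x,y)$ is spread. By Theorem \ref{T-Cone}, $R$ vanishes at $x$. Such points $x$ are dense, and $M$ is flat. By the Gauss--Bonnet formula, $M$ is then neither a sphere nor a projective plane.

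Conversely, a complete flat surface is the quotient of $\bR^2$ by a group containing a group $\Lambda\simeq\bZ^j$ of translations with finite index. Since $\Lambda/2\Lambda$ is finite, the segments from $x$ to $y$ have finitely many midpoints. The midpoints of the segments whose interior avoids $x$ and $y$ form a blocking set.

\subsection{Proof of Corollary \ref{C-Surf}}

The geodesics of a totally geodesic surface are geodesics of $M$. The trace on this surface of a blocking set in $M$ is therefore a blocking set in the surface, and (a) follows from Theorem \ref{T-Surf}. In (b), the fixed point set of the isometry is a totally geodesic two-sphere, which cannot be flat.

\section{Proof of Theorem \ref{T-NoConj}}\label{S-NoConj}

For $a\in S_xM$, set $\gamma_a(t):=\exp(ta)$. Let $J_a(t)h:=d(\exp_x)_{ta}(th)$, for $h\perp a$, be the Jacobi tensor along $\gamma_a$ with $J_a(0)=0$ and $J_a'(0)=\Id$. The following fact comes from the work of Hopf and Green \cite{Green}; we recall its proof.

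\begin{Lem}\label{L-Green}
If the complete geodesic $\gamma_a$ has no conjugate points, then
$$
\int_1^\infty\|J_a(t)^{-1}\|^2dt<\infty\,.
$$
\end{Lem}

\begin{proof}
For $s\ne0$, let $K_s$ be the normal Jacobi tensor with $K_s(0)=\Id$ and $K_s(s)=0$. For $s,t>0$ one has $K_s(t)=J_a(t)\int_t^s(J_a^TJ_a)^{-1}$, so that
$$
K_s'(0)-K_1'(0)=\int_1^s(J_a^TJ_a)^{-1}dt\,.
$$
The index form of the field equal to $K_{-1}h$ on $[-1,0]$ and to $K_sh$ on $[0,s]$ is $\la(K'_{-1}(0)-K'_s(0))h,h\ra$, and it is nonnegative. Hence $K'_s(0)\le K'_{-1}(0)$, and we conclude by taking traces.
\end{proof}

\subsection{Proof of statement (a)}

Assume that $R\ne0$ at each point of a nonempty open set $U_0$.

\subsubsection{A smooth family of cones}

For $r=(x,y)$, let $\cI_\de(r)$ be the space of homogeneous polynomials of degree $\de$ on $T_xM$ which vanish on $F^{-1}(r)\setminus Z$. This space is cut out by finitely many vectors of $F^{-1}(r)\setminus Z$ imposing independent conditions. These vectors extend to branches, which cut out a smooth vector bundle near $r$, of rank $\dim\cI_\de(r)$. The fiber of this bundle at $r'$ contains $\cI_\de(r')$. Hence $\dim\cI_\de$ is upper semicontinuous, and $\cI_\de$ coincides with this bundle near any local minimum point $r$ of its dimension.

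By Theorem \ref{T-Cone}, the closed sets $\{\cI_\de\ne0\}$, for $\de\ge1$, cover $G\cap(U_0\times M)$. By Baire's theorem, one of them contains a nonempty open set. Take a point of that open set where $\dim\cI_\de$ is minimal. Near this point, we obtain a product $U\times V$ of open sets and nonzero homogeneous polynomials $P_{x,y}$ of degree $\de$, smooth in $(x,y)\in U\times V$, such that
\be\label{Pv}
P_{x,y}(v)=0\quad\hbox{ for all }v\in F^{-1}(x,y)\setminus Z\,.
\ee

Fix $x\in U$. We shall prove that the set $A_x$ of vectors $a\in S_xM$ which are forward recurrent under $\Phi_t$, and whose geodesic has no conjugate points and enters $V$ at a positive time, is negligible. By the theorems of Fubini and of Poincar\'e, this contradicts (H).

\subsubsection{Two negligible sets of directions}

Use linear coordinates on $T_xM$. For each multi-index $\alpha$, set $P_\alpha(a,y):=(\partial_v^\alpha P_{x,y})(a)$ on $S_xM\times V$. Let $\nu(a,y)\le\de$ be the least $|\alpha|$ such that $P_\alpha(a,y)\ne0$. The function $\nu$ is upper semicontinuous.

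First, consider the functions $H_\alpha(a,t):=P_\alpha(a,\gamma_a(t))$, on the open set where $t>0$ and $\gamma_a(t)\in V$. Call $(a,t)$ \emph{good} if, for each $\alpha$, the equality $H_\alpha(a,t)=0$ implies $dH_\alpha(a,t)=0$. The other points lie in finitely many smooth hypersurfaces. Hence, for $a$ outside a negligible set $A'$, the point $(a,t)$ is good for almost every $t>0$ such that $\gamma_a(t)\in V$.

Next, the set $\{P_\alpha=0\,,\ \partial_aP_\alpha\ne0\}$ is a smooth hypersurface of $S_xM\times V$. Its points where $\partial_yP_\alpha=0$ are critical points of its projection on $S_xM$. By Sard's theorem, the set
$$
A'':=\{a\,|\,P_\alpha=0\,,\ \partial_yP_\alpha=0\hbox{ and }\partial_aP_\alpha\ne0\hbox{ at }(a,y)\hbox{ for some }\alpha\hbox{ and some }y\in V\}
$$
is negligible.

\subsubsection{Conclusion}

We show that $A_x\setminus A'\subset A''$. Let $a\in A_x\setminus A'$. Let $\nu_0$ be the minimum of $\nu(a,\gamma_a(t))$ over all $t$ such that $(a,t)$ is good, and let $t_0$ be a time where it is attained. By (\ref{Pv}), one has $\nu_0\ge1$. Choose a compact neighborhood $V'\subset V$ of $\gamma_a(t_0)$ on which $\nu(a,\cdot)\le\nu_0$.

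By recurrence, $\gamma_a$ spends an infinite amount of positive time in $V'$. By Lemma \ref{L-Green}, there are times $t_j$ such that $(a,t_j)$ is good and
$$
y_j:=\gamma_a(t_j)\in V'\,,\qquad y_j\to y\in V'\,,\qquad\|J_a(t_j)^{-1}\|\to0\,.
$$
By minimality $\nu(a,y_j)=\nu_0$, and by semicontinuity $\nu(a,y)=\nu_0$. There is thus a multi-index $\alpha$ with $|\alpha|=\nu_0-1$ such that the polynomial $\partial_v^\alpha P_{x,y}$ vanishes at $a$ and has nonzero differential there. Its radial derivative at $a$ is zero by homogeneity, so that $\partial_aP_\alpha(a,y)\ne0$.

Now $H_\alpha(a,t_j)=0$, and therefore $dH_\alpha(a,t_j)=0$. This means that, at $(a,y_j)$,
$$
\partial_yP_\alpha\big(\dot\gamma_a(t_j)\big)=0\,,\qquad\partial_yP_\alpha\big(J_a(t_j)h\big)=-\partial_aP_\alpha(h)\quad\hbox{ for all }h\perp a\,.
$$
Hence $|\partial_yP_\alpha(a,y_j)|\le\|J_a(t_j)^{-1}\|\,|\partial_aP_\alpha(a,y_j)|\to0$. Thus $\partial_yP_\alpha(a,y)=0$ and $a\in A''$. This proves statement (a).

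\subsection{Proof of statements (b) and (c)}

The unit vectors based in $U$ whose geodesic enters $V$ at a positive time form a nonempty open set. A manifold without conjugate points therefore satisfies (H), which gives (b).

For (c), we use the KAM theorem \cite{Poschel}. If $g$ is close enough to a given flat metric on the torus, a set of positive measure in $T^*M$ is filled with invariant tori which are $C^1$ graphs over $M$, and on which the geodesic flow is conjugate to a linear flow with dense orbits. Such a torus is Lagrangian \cite{Herman}, and so it is the graph of a closed $1$-form of constant norm. This form calibrates the corresponding geodesics in the universal cover, so that they have no conjugate points.

By homogeneity, we obtain an invariant subset of $SM$ of positive measure, consisting of geodesics which are dense in $M$ and have no conjugate points. This set is covered by countably many images under the flow of its part lying above $U$. That part therefore has positive measure, and (H) holds.

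\section{Discussion of the examples}\label{S-ProofEx}

In Example \ref{E-Sphere}, if $y\ne\pm x$, all segments from $x$ to $y$ lie on one great circle, and the midpoints of its two arcs block them. The pair $(x,x)$ is blocked by $-x$. The meridians from $x$ to $-x$ have pairwise disjoint interiors, so that no finite set blocks them.

In Example \ref{E-Hyp}, there is at most one nonconstant segment between two given points.

In Example \ref{E-Prod} (a), let $M=\bR^N/\Lambda$ and $n\geq m+1$. In local coordinates, take the branches $v_\lambda(x,y)=y-x+n\lambda$ with $\lambda\in\Lambda$, near a pair with $x\ne y$. A translate of a lattice is spread, so that a finite subfamily is $2D$-spread near that pair. The points $z_k=x+\frac kn(y-x)$, for $0\le k\le n$, are pairwise independent nodes.

In Example \ref{E-Prod} (b), let $M=\bS^2\times(\bR/\bZ)$. Let $O$ be the set of pairs $x=(p,s)$ and $y=(p',s')$ with $p'\ne\pm p$ and $0<s,s'<1$. Let $b(p,p')$ be the initial velocity of the shortest arc from $p$ to $p'$, parametrized by $[0,1]$. For $n\ge2$ and $i\in\bZ$, the maps
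$$
v_i(x,y):=\big(b(p,p'),\,s'-s+ni\big)
$$
are pairwise non-proportional branches. For $0\le k\le n$, the point $z_k:=\exp(\frac knv_i)$ does not depend on $i$, and is therefore a node. For $j<k$, the pair $(x,y)$ is locally a smooth function of $(z_j,z_k)$, obtained by extending the arc between these two points in fixed proportions. The nodes are thus pairwise independent, although $M$ is nowhere flat. Here all the $v_i(x,y)$ lie in one plane of $T_xM$.

\end{document}
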